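\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand\F{\mathbb{F}}
\newcommand\cL{\mathcal{L}}
\newcommand\cB{\mathcal{B}}
\newcommand\hull{\mathrm{hull}}
\newcommand\DD{\mathrm{D}}
\newcommand\TD{\widetilde{\mathrm{D}}}
\newcommand\Hem{\mathrm{Hem}}
\renewcommand\labelenumi{(\roman{enumi})}

\begin{document}

\centerline{\bf The Classification of Bipartite P- and Q-polynomial}
\centerline{\bf Association Schemes of Large Diameter}

\bigskip\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract.\ }
Let $Y$ denote a bipartite P- and Q-polynomial association scheme with
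$D\geq 73$ classes. We determine $Y$ up to isomorphism. We prove that $Y$
is the $2D$-gon, the $D$-cube, the folded $2D$-cube, a dual polar scheme
$\DD_D(q)$, a Hemmeter scheme ($q$ odd), or a twisted dual polar scheme
($q$ even). By a theorem of Caughman, the problem is to find the bipartite
distance-regular graphs with $c_i=(q^i-1)/(q-1)$ for an integer $q\geq 2$.
We show that such a graph exists only if $q$ is a prime power, and that in
this case there are exactly two. We assume nothing about automorphisms or
local structure. This completes the classification of the imprimitive P-
and Q-polynomial schemes with at least $73$ classes.

\section{Introduction}

Bannai and Ito \cite{BI} asked for a classification of the P- and
Q-polynomial schemes of large diameter; see \cite{DKT} for a survey. The
antipodal schemes were treated by Dickie and Terwilliger \cite{DT}.
Caughman, MacLean and Terwilliger \cite{CMT} determined the Terwilliger
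algebra of an almost-bipartite scheme, with a classification in view, and
Lang and Terwilliger \cite{LT} obtained that classification for $D\geq4$.
For bipartite schemes, Caughman determined the Terwilliger algebra
\cite{C1} and used it to restrict the intersection numbers \cite{C2}. He
showed that for $D\geq 12$, apart from the polygon, the cube and the folded
cube, one has
\begin{equation}\label{ci}
c_i=\frac{q^i-1}{q-1}\qquad(0\leq i\leq D)
\end{equation}
for an integer $q\geq 2$. Miklavi\v{c} \cite{Mi} extended this to $D\geq9$.

Equation (\ref{ci}) does not determine the scheme. It holds for the dual
polar graph $\DD_D(q)$, for the Hemmeter graph $\Hem_D(q)$ \cite{BH}, and
for the graphs $\TD_D(q)$ recently constructed by Qiao, Xia, Ge and Koolen
\cite{QXGK}. The Terwilliger algebra cannot tell these graphs apart, since
by \cite{C1} its structure depends only on the intersection numbers. In
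this article we show that for $D\geq 73$ there are no further examples.

We now outline the argument. Let $\Gamma$ denote a bipartite
distance-regular graph which satisfies (\ref{ci}). The classical
characterizations of dual polar graphs \cite{BW}, \cite{Ca} start from a
rich supply of convex subgraphs, and our main task is to produce such a
supply. We call an edge {\em central} whenever it spans, together with any
vertex, a convex subgraph of the least possible diameter. We show that an
edge is central as soon as it passes a local test for most pairs of
neighbors of one end (Theorem \ref{criterion}). We then study the geodesics
between two vertices at distance $4$ in general position. These form a
projective space, and by deforming this space we find the required edges
(Theorem \ref{hexthm}). It follows that every vertex lies on a central edge
(Theorem \ref{everyvertex}).

There are then three cases. If all edges are central, we obtain $\DD_D(q)$
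(Theorem \ref{allproj}). If the central edges form a perfect matching, we
obtain $\Hem_D(q)$ (Theorem \ref{noproj}). Otherwise $\Gamma$ is an
extension of $\DD_{D-1}(q)$, and we determine all such extensions (Theorems
\ref{extension}, \ref{labels}). Our main results are Theorems \ref{main1}
and \ref{main2}.

Lemma \ref{triple} is a form of Terwilliger's balanced set condition
\cite{Te}. The convex subgraphs we use are descendents in the sense of
Tanaka \cite{Ta}, and the proof of Theorem \ref{allproj} follows Cameron
\cite{Ca}. The idea of attaching functions to generators, used in Sections
3 and 12, is taken from \cite{QXGK}.

\section{Schemes, Graphs, and Polar Spaces}

A P-polynomial scheme is the distance scheme of a distance-regular graph,
and we use the language of graphs throughout; see \cite{BCN} for the
definitions. We write $\partial$ for the distance, $\Gamma_i(x)$ for the
set of vertices at distance $i$ from $x$, and $\Gamma(x)=\Gamma_1(x)$.
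For an integer $q\geq2$ we abbreviate $[i]=(q^i-1)/(q-1)$. A graph has
{\em type} $(D,q)$ whenever it is bipartite and distance-regular with
diameter $D$ and $c_i=[i]$ $(0\leq i\leq D)$.

We use the Veblen--Young theorem, the fundamental theorem of projective
geometry, and the following three results.

\begin{theorem}\label{caughman}{\rm\cite{C2}}
A bipartite distance-regular graph with diameter $D\geq 12$ is Q-polynomial
if and only if it is the $2D$-gon, the $D$-cube, the folded $2D$-cube, or a
graph of type $(D,q)$ for some integer $q\geq2$.
\end{theorem}

\begin{theorem}\label{polar}{\rm\cite{BS}, \cite{Ti}}
Consider a finite partial linear space with $q+1\geq 3$ points on each
line. Suppose each point off a line is collinear with one or all of its
points, no point is collinear with all points, and some maximal singular
subspace is a projective space of dimension $n-1\geq3$. Then the space is a
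classical polar space of rank $n$ over $\F_q$. If it has $[n](q^{n-1}+1)$
points, then it is a hyperbolic quadric.
\end{theorem}

\begin{theorem}\label{near}{\rm\cite{BW}, \cite[Theorems 6.4.1, 9.4.4]{BCN}}
Let $\Sigma$ denote a distance-regular graph with diameter $n\geq4$ and
$c_i=[i]$, $b_i=q([n]-[i])$. If $\Sigma$ has no induced $K_{1,1,2}$, then
$q$ is a prime power and $\Sigma$ is one of the dual polar graphs
$\mathrm{B}_n(q)$, $\mathrm{C}_n(q)$.
\end{theorem}

\section{The Examples}

In this section, $q$ denotes a prime power and $n\geq2$. Let $W_0$, $W_1$
denote $n$-dimensional spaces over $\F_q$ with a nondegenerate pairing
$v_0\cdot v_1$. Write $v\in W=W_0\oplus W_1$ as $v_0+v_1$, and set
$B(v,v')=v_0\cdot v'_1$. Then $B(v,v)$ is a hyperbolic quadratic form. Its
maximal totally singular subspaces are the {\em generators}. They are the
vertices of $\DD_n(q)$, in which $\partial(x,x')=n-\dim(x\cap x')$. This
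graph has type $(n,q)$.

The {\em extended bipartite double} of a graph has two vertices $x^+,x^-$
for each vertex $x$, with $x^+$ adjacent to $y^-$ whenever $x,y$ are equal
or adjacent. The extended bipartite double of $\mathrm{B}_n(q)$ is
$\DD_{n+1}(q)$. For $q$ even, $\mathrm{C}_n(q)\cong\mathrm{B}_n(q)$. For
$q$ odd, the extended bipartite double of $\mathrm{C}_n(q)$ is the {\em
Hemmeter graph} $\Hem_{n+1}(q)$. It has type $(n+1,q)$ and is not
isomorphic to $\DD_{n+1}(q)$; see \cite[Section 9.4]{BCN}, \cite{BH}.

We now describe the third family. We include proofs for completeness.

\begin{definition}\label{labeldef}
A function $\ell$ is {\em homogeneous} whenever
$\ell(\lambda v)=\lambda\ell(v)$ for all $\lambda\in\F_q$. A {\em label
system} $\cL$ assigns to each generator $x$ a coset $\cL(x)$ of the dual
space $x^*$ in the space of homogeneous functions $x\to\F_q$. We require
that $\ell-\ell'$ be linear on $x\cap x'$ for all $\ell\in\cL(x)$,
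$\ell'\in\cL(x')$. The graph $\Gamma(\cL)$ consists of $\DD_n(q)$ together
with the pairs $(x,\ell)$, $\ell\in\cL(x)$. The pair $(x,\ell)$ is adjacent
to $x$, and to $(x',\ell')$ whenever $x,x'$ are adjacent and $\ell=\ell'$
on $x\cap x'$.
\end{definition}

\begin{lemma}\label{labeltype}
For any label system $\cL$, the graph $\Gamma(\cL)$ has type $(n+1,q)$.
\end{lemma}

\begin{proof}
The graph is bipartite with valency $[n]+q^n=1+q[n]=[n+1]$. For generators
$x,x'$ at distance $j$ put $\delta(x,x')=j$ and
$\delta(x,(x',\ell'))=\delta((x,\ell),x')=j+1$. Put
$\delta((x,\ell),(x',\ell'))=j$ if $\ell=\ell'$ on $x\cap x'$, and $j+2$
otherwise. Then $\delta$ changes by $1$ when its second argument crosses an
edge. It suffices to show that when $\delta=i$, exactly $[i]$ neighbors of
the second argument give the value $i-1$.

In the first three cases the counts are $[j]$, $1+q[j]$ and $[j]+q^j$.
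Suppose $\ell=\ell'$ on $x\cap x'$. Each of the $[j]$ neighbors $x''$ of
$x'$ nearer to $x$ is spanned by $x\cap x''$ and $x'\cap x''$, so it
carries exactly one label which agrees with both $\ell$ and $\ell'$.
Suppose $\ell\neq\ell'$ on $x\cap x'$. Then we count $x'$, the $q[j]$
neighbors over those $x''$, and the $q^{j+1}$ neighbors over the $q^j$
generators adjacent to $x'$ which meet $x$ in $\ker(\ell-\ell')$. The total
is $[j+2]$.
\end{proof}

\begin{example}\label{trivial}
If $\cL(x)=x^*$ for all $x$, then $\Gamma(\cL)\cong\DD_{n+1}(q)$. Indeed,
add to $W$ a hyperbolic plane with a nonzero singular vector $e$. Send $x$
to $x+\F_qe$, and send $(x,\ell)$ to the other generator containing
$\{v+\ell(v)e\mid v\in x\}$.
\end{example}

\begin{example}\label{twisted}
Suppose $q$ is even. The form $B$ is alternating on each generator $x$. Let
$\cL(x)$ consist of the square roots of the quadratic forms on $x$ with
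polar form $B$. This is a label system, and we write
$\TD_{n+1}(q)=\Gamma(\cL)$.
\end{example}

\begin{lemma}\label{noniso}
For $q$ even, $\TD_{n+1}(q)$ is not isomorphic to $\DD_{n+1}(q)$.
\end{lemma}

\begin{proof}
Suppose it is. The convex subgraph $\DD_n(q)$ then consists of the
generators through some point. The generators through a noncollinear point
select one label on each $x$, and adjacent labels agree. Squaring these
labels, we get a function $g$ on the singular vectors of $W$ with
$g(v+v')=g(v)+g(v')+B(v,v')$ for orthogonal singular $v,v'$. In particular
$g(v)=g(v_0)+g(v_1)$, and $g$ is additive on $W_0$ and on $W_1$. Hence
$B(v,v')=0$ for all orthogonal singular $v,v'$, which is false.
\end{proof}

\section{Graphs of Type $(D,q)$}

For the rest of this article we use the following notation.

\begin{definition}\label{setup}
Let $q\geq2$, $D\geq4$ denote integers, and let $\Gamma$ denote a graph of
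type $(D,q)$ with vertex set $X$. Put $k=[D]$ and $r=q+1$. For $x,y\in X$
let $C(x,y)$ denote the set of neighbors of $x$ which are nearer to $y$
than $x$ is. When $x$ is fixed, we call the vertices in $\Gamma(x)$ {\em
points} and the vertices in $\Gamma_2(x)$ {\em blocks}. The points of a
block $z$ are those in $C(x,z)$.
\end{definition}

Each block has $q+1$ points, and two distinct points lie on exactly $q$
blocks. Distinct blocks may have the same points. If $w$ is on a geodesic
from $x$ to $y$, then $C(x,w)\subseteq C(x,y)$.

\begin{lemma}\label{extend}
With reference to Definition \ref{setup}, suppose $\partial(x,y)=i$ and
$u\in\Gamma(x)\setminus C(x,y)$. Among the $q^i[D-i]$ neighbors $y'$ of $y$
in $\Gamma_{i+1}(x)$, exactly $q^i$ satisfy $u\in C(x,y')$.
\end{lemma}

\begin{proof}
We have $\partial(u,y)=i+1$ and $C(y,x)\subseteq C(y,u)$. The vertices in
question form $C(y,u)\setminus C(y,x)$.
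\end{proof}

The second largest eigenvalue of $\Gamma$ is $\theta=q[D-2]$
\cite[Corollary 8.4.2]{BCN}. Let $E$ denote its primitive idempotent, $A$
the adjacency matrix, and $J$ the all $1$'s matrix. The matrix
$G=(q^{-\partial(x,y)})$ satisfies $(A-\theta I)G=(r/q)J$, so $G=aJ+bE$
with $a>0$. Also $b>0$, since $G_{xx}>G_{xy}$ and $E_{xx}\geq E_{xy}$ for
$y\neq x$. Hence there exist Euclidean vectors $\hat x$ $(x\in X)$ with
$$\langle\hat x,\hat y\rangle=q^{-\partial(x,y)}.$$
For $\partial(x,y)=i\geq1$ define
$$\kappa(x,y)=\frac1r\Bigl(q\sum_{u\in C(x,y)}\hat u-([i]-r)\hat x\Bigr).$$
Since $\Gamma$ is bipartite, for all $w\in X$ we have
\begin{equation}\label{kappa}
\langle\kappa(x,y),\hat w\rangle
=q^{-\partial(x,w)}\bigl(1+(q-1)\,|C(x,y)\cap C(x,w)|\bigr).
\end{equation}
This equals $1$ if and only if $C(x,w)\subseteq C(x,y)$.

\begin{lemma}\label{triple}
With reference to Definition \ref{setup}, (i), (ii) hold below.
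\begin{enumerate}
\item $\kappa(x,y)=\kappa(y,x)$ for distinct $x,y\in X$.
\item Suppose $\partial(x,z)=2$ and $\partial(x,y)=\partial(z,y)=i\geq2$.
Put $\gamma=|C(x,y)\cap C(x,z)|$. Then
$|C(y,x)\cap C(y,z)|=[i-2]+\gamma q^{i-2}$. In particular, $\gamma=q+1$ if
and only if $C(y,x)=C(y,z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). Both vectors lie in the span of the $\hat w$ with $w$ on a geodesic
from $x$ to $y$. Both have inner product $1$ with each such $\hat w$.

\noindent(ii). Take the inner product of (i) with $\hat z$, and use
(\ref{kappa}).
\end{proof}

\begin{lemma}\label{special}
With reference to Definition \ref{setup}, suppose $\partial(x,z)=2$. For
$z'\in\Gamma_2(x)\cap\Gamma_2(z)$ let $\gamma(z')$ denote the number of
common neighbors of $x,z,z'$. Then $\gamma(z')\neq1$ for fewer than $q^3$
vertices $z'$.
\end{lemma}

\begin{proof}
Counting paths of length $2$ from $z$, we find there are $k-2+q(k-r)$
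vertices $z'$, and $\sum\gamma=r(k-2)$. Counting pairs of points of $z$, we
find $\sum\gamma(\gamma-1)=rq(q-1)$. Hence $\sum(\gamma-1)=q(q-1)$ and
$\sum(\gamma-1)^2=q^2(q-1)$.
\end{proof}

\section{Convex Subgraphs}

A nonempty set $K\subseteq X$ is {\em convex} whenever it contains every
geodesic between two of its vertices. We identify $K$ with the induced
subgraph, and write $K(x)=K\cap\Gamma(x)$. We write $\hull(S)$ for the
smallest convex set containing $S$. A convex set of diameter $2$, $3$,
$D-1$ is called a {\em quad}, {\em hex}, {\em max}, respectively.

\begin{lemma}\label{convex}
With reference to Definition \ref{setup}, let $K$ denote a convex set of
diameter $i$.
\begin{enumerate}
\item $K$ is regular with valency $[i]$. For each $x\in K$ there exists
$y\in K$ at distance $i$ from $x$, and then $K(x)=C(x,y)$.
\item If $L$ is convex and $K(x)\subseteq L(x)$ for some $x\in K\cap L$,
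then $K\subseteq L$. A proper convex subset of $K$ has diameter less than
$i$.
\item For each $w\in X$ there exists $g\in K$, called the {\em gate} of
$w$, such that $\partial(w,x)=\partial(w,g)+\partial(g,x)$ for all
$x\in K$. Consequently $K(x)\cap C(x,w)=C(x,g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $i\geq1$.

\noindent(i). For an edge $xu$ of $K$, the bipartite graph between
$K(x)\setminus\{u\}$ and $K(u)\setminus\{x\}$ has valency $q$. So $K$ is
regular, and a pair at distance $i$ shows that the valency is $[i]$. Hence
any geodesic in $K$ of length less than $i$ can be prolonged in $K$.

\noindent(ii). A convex subset of $K$ with the same valency as $K$ equals
$K$.

\noindent(iii). For $x,y$ as in (i), the vector $\kappa(x,y)$ lies in the
span of $\{\hat v\mid v\in K\}$ and has inner product $1$ with each of
these vectors. So it does not depend on $x,y$. Let $d$ denote the distance
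from $w$ to $K$, and suppose $\partial(w,x)=d+j$. By (\ref{kappa}), exactly
$[j]$ vertices of $K(x)$ are nearer to $w$. Thus $[1][2]\cdots[j]$ paths of
length $j$ in $K$ lead from $x$ to a vertex at distance $d$ from $w$. If
$g(x)$ is the end of one such path, then the $[1][2]\cdots[j]$ geodesics
from $x$ to $g(x)$ account for all of them. So $g(x)$ is unique. It follows
that $g(x)=g(x')$ for adjacent $x,x'\in K$, so $g(x)$ is constant.
\end{proof}

Observe that a quad is a complete bipartite graph $K_{r,r}$.

\begin{corollary}\label{modular}
With reference to Definition \ref{setup}, let $K\subseteq K'$ denote convex
sets of diameters $i-1$, $i$. Then each vertex of $K'$ is within distance
$1$ of $K$. If a convex set $L\subseteq K'$ of diameter $j$ meets $K$, then
$K\cap L$ has diameter at least $j-1$.
\end{corollary}

\begin{proof}
The first assertion follows from Lemma \ref{convex}(i),(iii). Pick
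$x\in K\cap L$ and $w\in L$ at distance $j$. The gate of $w$ in $K$ lies in
$L$, at distance at least $j-1$ from $x$.
\end{proof}

\section{Closed Pairs}

A set $U\subseteq\Gamma(x)$ is {\em closed} whenever each block with two
points in $U$ has all its points in $U$. If $K$ is convex and $x\in K$,
then $K(x)$ is closed. We call the pair $(x,y)$ closed whenever $C(x,y)$ is
closed. In this section we show that a pair is either closed or far from
closed, and that closed pairs give convex subgraphs.

\begin{lemma}\label{robust}
With reference to Definition \ref{setup}, suppose $\partial(x,y)=i\geq2$
and $(x,y)$ is not closed. Then at least $q^{2i-5}$ vertices
$y'\in\Gamma_2(y)$ satisfy $2\leq|C(y,y')\cap C(y,x)|\leq q$. In particular
$(y,x)$ is not closed.
\end{lemma}

\begin{proof}
Pick a block $z$ with $\gamma$ points in $C(x,y)$, where
$2\leq\gamma\leq q$. Then $\partial(z,y)=i$. If $i=2$ we take $y'=z$, so
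assume $i\geq3$. Put $S=C(y,x)\cap C(y,z)$, so that
$|S|=[i-2]+\gamma q^{i-2}$ by Lemma \ref{triple}(ii). Put
$$Z=\Gamma_2(y)\cap\Gamma_{i-2}(z)\cap\Gamma_i(x).$$
For $y'\in Z$ we have $C(y,y')\subseteq C(y,z)$. Put
$a(y')=|C(y,y')\cap S|=|C(y,y')\cap C(y,x)|$.

We count the edges between $C(y,z)$ and $Z$. Each of the
$(r-\gamma)q^{i-2}$ vertices in $C(y,z)\setminus S$ has $[i-1]$ neighbors
in $Z$. The neighbors in $Z$ of $s\in S$ form $C(s,z)\setminus C(s,x)$. By
Lemma \ref{triple}(ii) there are $(r-\gamma_s)q^{i-3}$ of them, where
$\gamma_s=|C(x,s)\cap C(x,z)|$. Moreover
$\sum_{s\in S}\gamma_s=\gamma[i-1]$. Therefore
$$\sum_{y'\in Z}\bigl(r-a(y')\bigr)=(r-\gamma)q^{i-2}[i-1],\qquad
\sum_{y'\in Z}a(y')=q^{i-3}\bigl(r|S|-\gamma[i-1]\bigr).$$
Since $r(a-1)=qa-(r-a)$, we obtain
$$\sum_{y'\in Z}\bigl(a(y')-1\bigr)=q^{i-2}\bigl(|S|-[i-1]\bigr)
=(\gamma-1)q^{2i-4}.$$
For $y'\in Z$ we have $C(x,z)\subseteq C(x,y')$, so $C(x,y')\neq C(x,y)$.
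Hence $a(y')\leq q$ by Lemma \ref{triple}(ii), and the result follows.
\end{proof}

\begin{theorem}\label{closedconvex}
With reference to Definition \ref{setup}, suppose $(x,y)$ is closed and
$\partial(x,y)=i$. Then $\hull(x,y)$ has diameter $i$.
\end{theorem}

\begin{proof}
Assume $i\geq2$. Put $\kappa=\kappa(x,y)$ and
$K=\{w\mid\langle\kappa,\hat w\rangle=1\}$. Call $x'$ a {\em base} whenever
there is a closed pair $(x',y')$ at distance $i$ with
$\kappa(x',y')=\kappa$. In this case
\begin{equation}\label{base}
K=\{w\mid C(x',w)\subseteq C(x',y')\}
\end{equation}
by (\ref{kappa}). So $K$ contains each geodesic from $x'$ to a vertex of
$K$. Moreover $x'$ has $[i]$ neighbors in $K$. Since $C(x',y')$ is closed,
each of these has $[i]$ neighbors in $K$. By Lemmas \ref{triple}(i) and
\ref{robust}, $y'$ is also a base.

We claim each $z\in K\cap\Gamma_2(x)$ is a base. Observe $\partial(z,y)$ is
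$i$ or $i-2$. In the first case $C(y,z)=C(y,x)$ by Lemma \ref{triple}(ii),
and the claim follows. In the second case pick
$s\in C(y,x)\setminus C(y,z)$. Then $s$ is at distance $i-1$ from $x$ and
$z$, and it has $[i]>2[i-1]$ neighbors in $K$. So one of these, say $y'$,
is at distance $i$ from both $x$ and $z$. By (\ref{base}) we have
$C(x,y')=C(x,y)$, and the first case applies with $y'$ in place of $y$.

The claim holds with any base in place of $x$, and $K$ is connected. Hence
$K$ is regular with valency $[i]$. For $w\in K$ put
$K_j=K\cap\Gamma_j(w)$. Counting edges, we find
$[j+1]|K_{j+1}|\geq([i]-[j])|K_j|$ for $0\leq j<i$. For $w=x$ equality
holds throughout, and $K_j$ is empty for $j>i$. Comparing the two
expressions for $|K|$, we see the same is true for every $w\in K$. Thus $K$
is convex with diameter $i$.
\end{proof}

\section{Central Edges}

\begin{definition}
With reference to Definition \ref{setup}, an edge $xc$ is {\em central}
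whenever $\hull(x,c,y)$ has diameter
$\max\{\partial(x,y),\partial(c,y)\}$ for all $y\in X$.
\end{definition}

\begin{lemma}\label{join}
With reference to Definition \ref{setup}, let $K$ denote a convex set of
diameter $i$ which contains a central edge $xc$. If $w$ is at distance $d$
from $K$, then $\hull(K,w)$ has diameter at most $i+d$.
\end{lemma}

\begin{proof}
First suppose $w\in\Gamma(x)\setminus K$. By Lemmas \ref{convex}(i) and
\ref{extend}, there exists $y'\in\Gamma_{i+1}(x)$ with
$K(x)\cup\{w\}\subseteq C(x,y')$. Then $\hull(x,c,y')$ has diameter $i+1$
and contains $K$ and $w$.

In general, let $g$ denote the gate of $w$ in $K$, and put
$j=\max\{\partial(x,g),\partial(c,g)\}$. Then $L=\hull(x,c,w)$ has diameter
$j+d$, and $K\cap L$ has diameter at least $j$. Adjoining to $K$ a vertex
of $L(x)\setminus K$ raises the diameter of $K$ by one, and that of
$K\cap L$ by at least one. After at most $d$ steps we have $L\subseteq K$.
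\end{proof}

\begin{theorem}\label{criterion}
With reference to Definition \ref{setup}, suppose $D\geq73$, and let $xc$
denote an edge. Call a pair of distinct points $u,u'\in\Gamma(x)$ {\em
exceptional} unless $x,u,u'$ lie in a quad or $x,c,u,u'$ lie in a hex. If
there are at most $q^{2D-9}$ exceptional pairs, then $xc$ is central.
\end{theorem}

\begin{proof}
Suppose $\partial(x,y)=D-1$, $c\in C(x,y)$, and $(x,y)$ is not closed.
Applying Lemma \ref{robust} twice, we find at least $q^{2D-7}$ blocks which
have between $2$ and $q$ points in $C(x,y)$. Let $u,u'\in C(x,y)$ lie on
such a block, and suppose this pair is not exceptional. Let $K$ denote the
quad or hex from the statement, and $g$ the gate of $y$ in $K$. Then
$C(x,g)=K(x)\cap C(x,y)$ contains $u,u'$. It is not all of $K(x)$, since
$K(x)$ is closed. So $K$ is a hex, and $g$ is a block through $c,u,u'$.
Fewer than $q^2k<q^{D+2}$ pairs lie on a block through $c$. Each pair lies
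on $q$ blocks, so $q^{2D-7}\leq q(q^{2D-9}+q^{D+2})$, a contradiction.

Now suppose $c\in C(x,y)$ and $\partial(x,y)<D-1$. By Lemma \ref{extend},
$C(x,y)$ is an intersection of sets $C(x,y')$ with $\partial(x,y')=D-1$, so
it is closed. If $\partial(x,y)=D$, then $C(x,y)=\Gamma(x)$ is closed. By
Theorem \ref{closedconvex}, $\hull(x,c,y)$ has the required diameter
whenever $c\in C(x,y)$. If $c\notin C(x,y)$, apply this to a vertex $y'$
from Lemma \ref{extend} with $c\in C(x,y')$.
\end{proof}

\begin{lemma}\label{spread}
With reference to Definition \ref{setup}, suppose $D\geq73$. If more than
$r^5$ neighbors of $x$ lie on central edges, then $x$ lies on a central
edge.
\end{lemma}

\begin{proof}
Suppose not. Let $\mathcal Q$ denote the set of quads through $x$ which
contain a central edge. These cover more than $r^5$ points, so
$|\mathcal Q|>r^4\geq[3]^2$.

Let $z$ denote a block such that $H=\hull(x,z)$ is not a quad. By Theorem
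\ref{criterion} such a block exists. For $Q\in\mathcal Q$ the set
$\hull(Q,z)$ contains $H$, and has diameter at most $4$ by Lemma
\ref{join}. These sets are not all equal, since $r^5>[4]$. So $H$ is a hex.
By Corollary \ref{modular}, $H(x)$ meets $Q(x)$ for each $Q\in\mathcal Q$.

Hence some point $c$ lies in more than $[3]$ members of $\mathcal Q$. No
two of these share another point. So $c\in\hull(x,z)$ for every $z$ as
above, and $xc$ is central by Theorem \ref{criterion}.
\end{proof}

\section{Generic Vertices at Distance Four}

\begin{definition}\label{plain}
With reference to Definition \ref{setup}, an ordered pair $(a,t)$ of
vertices at distance $3$ is {\em plain} whenever (P1), (P2) hold below.
\begin{itemize}
\item[(P1)] Any two vertices of $C(t,a)$ have exactly one common neighbor
in $C(a,t)$.
\item[(P2)] If three vertices of $C(t,a)$ have no common neighbor in
$C(a,t)$, then $t$ is their only common neighbor.
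\end{itemize}
Fix $x\in X$. A vertex $y\in\Gamma_4(x)$ is {\em plain} whenever $(x,h)$
and $(u,y)$ are plain for all $h\in C(y,x)$, $u\in C(x,y)$. Two vertices in
$\Gamma_4(x)$, possibly equal, are {\em linked} whenever they have at least
two common neighbors in $\Gamma_3(x)$. We call $y$ {\em generic} whenever
each vertex within three links of $y$ is plain.
\end{definition}

By (P1), the sets $C(a,t)$ and $C(t,a)$ are the points and lines of a
projective plane of order $q$.

\begin{lemma}\label{count}
With reference to Definition \ref{setup}, suppose $D\geq73$. For at least
half of the vertices $x$, the proportion of vertices in $\Gamma_4(x)$ which
are not generic is at most $r^{33}/k$.
\end{lemma}

\begin{proof}
Put $k_i=|\Gamma_i(x)|$. Call an ordered triple of vertices at mutual
distance $2$ {\em special} unless it has exactly one common neighbor. By
Lemma \ref{special} there are at most $|X|k_2q^3$ special triples.

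If $(a,t)$ fails (P1), then $t$ is a common neighbor of $z,z'$ for some
special triple $(a,z,z')$. Each triple gives at most $r$ such pairs.
Suppose $(a,t)$ satisfies (P1) and fails (P2) at $z_1,z_2,z_3$. This triple
is special. It determines $t$, the point on $z_1,z_2$, the point on
$z_1,z_3$, and then $a$, each in at most $r$ ways. So at most
$|X|k_2q^3(r+r^4)\leq|X|k_2r^7$ pairs are not plain. Since
$k_2/k_3=[3]/(k-r)\leq r^2/k$, their proportion is at most $r^9/k$.

By distance-regularity, and since $[4]\leq r^3$, the proportion of pairs
$(x,y)$ at distance $4$ with $y$ not plain is at most $2r^{12}/k$. A vertex
is linked to at most $\binom{[4]}{2}r\leq r^7/2$ vertices. So the
proportion of pairs with $y$ not generic is at most $r^{33}/(4k)$, and the
result follows.
\end{proof}

For $y\in\Gamma_4(x)$, consider the vertices on geodesics from $x$ to $y$.
We call those at distance $1$, $2$, $3$ from $x$ the {\em points}, {\em
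lines}, {\em planes} of $y$.

\begin{lemma}\label{pg3}
With reference to Definition \ref{plain}, suppose $y$ is plain. Then its
points, lines and planes are those of a projective space of dimension $3$
and order $q$. In particular $q$ is a prime power.
\end{lemma}

\begin{proof}
For points $u,u'$ of $y$, Lemma \ref{triple}(ii) shows
$C(y,u)\cap C(y,u')\neq\emptyset$. So $u,u'$ lie in a plane, and hence on a
line. The point $u$ is on $[3]$ lines and $q[3]=[4]-1$, so this line is
unique. Two lines through $u$ lie in a plane, since $(u,y)$ is plain. Hence
the Veblen--Young axiom holds. The space has $[4]$ points, and the $[4]$
planes of $y$ have distinct sets of lines.
\end{proof}

\section{The Fibres of a Generic Vertex}

In this section we fix $x\in X$. Let $y$ be plain, and let $h_1,h_2$ denote
distinct planes of $y$. They have one common line, so they have exactly $q$
common neighbors in $\Gamma_4(x)$. We call these the {\em
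$(h_1,h_2)$-variants} of $y$. One of them is $y$.

Let $y'$ denote a plain variant. There is a unique collineation
$\varphi_{y'}$ from the space of $y$ to the space of $y'$ which fixes each
point of $h_1$ and $h_2$. Indeed, the identity maps on $h_1$ and $h_2$ are
induced by semilinear maps. These are proportional on the common line, so
after scaling they have a common extension. Uniqueness holds because a
collineation fixing two hyperplanes pointwise is the identity.

\begin{lemma}\label{variants}
With reference to Definition \ref{plain}, suppose each vertex linked to $y$
is plain. Let $y'$ run through the $(h_1,h_2)$-variants of $y$.
\begin{enumerate}
\item Let $h$ denote a plane of $y$ which meets $h_1,h_2$ in distinct lines
$z_1,z_2$. Then $\varphi_{y'}(h)$ runs through the $q$ common neighbors of
$z_1,z_2$ in $\Gamma_3(x)$.
\item Let $z$ denote a line of $y$ which meets $h_1,h_2$ in distinct points
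$v_1,v_2$. Then $\varphi_{y'}(z)$ runs through the $q$ blocks on $v_1,v_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case it suffices to show that the image determines $y'$.

\noindent(i). The planes $h_1,h_2,\varphi_{y'}(h)$ of $y'$ have a common
point $u$ and no common line. By (P2) for $(u,y')$, their only common
neighbor is $y'$.

\noindent(ii). Pick a plane $h$ of $y$ through $z$, and define $z_1,z_2$ as
in (i). The lines $z_1,z_2,\varphi_{y'}(z)$ are not concurrent. By (P2)
they determine $\varphi_{y'}(h)$, and (i) applies.
\end{proof}

\begin{lemma}\label{fibre}
With reference to Definition \ref{plain}, suppose each vertex linked to $y$
is plain. Let $a$ denote a point of $y$. For distinct planes $h_1,h_2$ of
$y$ which miss $a$, put
$$F(y,a)=\{\varphi_{y'}(a)\mid y'\mbox{ is an $(h_1,h_2)$-variant of }y\}.$$
\begin{enumerate}
\item $F(y,a)$ does not depend on $h_1,h_2$.
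\item Let $y'$ denote any variant of $y$, and suppose each vertex linked to
$y'$ is plain. Then $F(y',\varphi_{y'}(a))=F(y,a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h,z_1,z_2$ be as in Lemma \ref{variants}(i), with $a$ in $h$. The
restriction of $\varphi_{y'}$ to $h$ is the only collineation onto
$\varphi_{y'}(h)$ which fixes $z_1,z_2$ pointwise. So by Lemma
\ref{variants}(i),
\begin{equation}\label{inplane}
\mbox{the set $\{\varphi_{y'}(a)\}$ depends only on $h,a,z_1,z_2$.}
\end{equation}

\noindent(i). It suffices to replace $h_2$ by another plane $h_3$ missing
$a$. Suppose $h_1,h_2,h_3$ have no common line. Apply (\ref{inplane}) to
the plane $h$ spanned by $a$ and $h_2\cap h_3$; this plane meets $h_2$ and
$h_3$ in the same line. If $h_1,h_2,h_3$ have a common line, pass from
$h_2$ to $h_3$ by way of a plane which contains neither $a$ nor that line.

\noindent(ii). Say $y'$ is an $(h_1,h_2)$-variant. If $h_1,h_2$ miss $a$,
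use these planes to compute both sets. If $a$ is in $h_1$, then
$\varphi_{y'}(a)=a$. Pick two lines $z_1,z_2$ of $h_1$ missing $a$. In each
of $y,y'$ there are planes which meet $h_1$ in exactly these lines. Now
apply (\ref{inplane}) with $h=h_1$. The case of $h_2$ is the same.
\end{proof}

We call $F(y,a)$ the {\em fibre} of $a$. It contains $a$ and has at most
$q$ elements.

\begin{lemma}\label{design}
With reference to Definition \ref{plain}, suppose $y$ is generic, and let
$z$ denote a line of $y$. The fibres of the points of $z$ are disjoint and
have a common size. Let $\cB$ denote the set of blocks which meet at least
two of these fibres. Each block in $\cB$ meets all of them. Moreover $\cB$
is the class of $z$ under the equivalence relation generated by having two
common points.
\end{lemma}

\begin{proof}
Let $a,b,e$ denote distinct points of $z$. Pick $v\in F(y,a)$ and
$v'\in F(y,b)$. We pass to a variant three times, each time using planes
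which meet the current image of $z$ in two given points. With the points
$b,e$ we can move $a$ to $v$. With the points $v,e$ we can then move $b$ to
$v'$, by Lemma \ref{fibre}(ii). In particular $v\neq v'$. With the points
$v,v'$ we can then move the line to any block on $v,v'$, by Lemma
\ref{variants}(ii). By Lemma \ref{fibre}, each point of $z$ stays in its
fibre during these steps. Consecutive images of $z$ have two common points.
This gives every assertion except that about sizes. For that, observe
$|\cB|=q\,|F(y,a)|\,|F(y,b)|$ for all distinct points $a,b$ of $z$.
\end{proof}

\begin{theorem}\label{hexthm}
With the notation of Lemma \ref{design}, let $F_0,\ldots,F_q$ denote the
fibres, $f$ their size, and $U$ their union. Then one of (i), (ii) holds
below.
\begin{enumerate}
\item $f=1$, and $U=Q(x)$ for a quad $Q$ through $x$.
\item $f=q$, and $U\cup\{c\}=H(x)$ for a hex $H$ through $x$ and a point
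$c$. Each block with two points in $F_j$ has point set $F_j\cup\{c\}$.
\end{enumerate}
\end{theorem}

\begin{proof}
For blocks $w,w'$ define
$$\tilde w=\hat x+q\hat w-\sum_{u\in C(x,w)}\hat u,\qquad
\Delta_{ww'}=\begin{cases}
|C(x,w)\cap C(x,w')|-1&\mbox{if }\partial(w,w')\leq2,\\
0&\mbox{if }\partial(w,w')=4.\end{cases}$$
The vector $\tilde w$ is orthogonal to $\hat x$ and to $\hat u$ for each
point $u$. Using this we find
\begin{equation}\label{gram}
\langle\tilde w,\tilde w'\rangle=(1-q^{-2})(q^2\delta_{ww'}-\Delta_{ww'}).
\end{equation}
Observe $|\cB|=qf^2$, and each point of $U$ is on $qf$ blocks of $\cB$. Let
$e$ denote the number of ordered pairs in $\cB$ at distance $4$. By
(\ref{gram}),
$$\Bigl\|\sum_{w\in\cB}\tilde w\Bigr\|^2
=(1-q^{-2})\bigl(q^2f^2(f-1)(f-q)-e\bigr).$$
Since $1\leq f\leq q$, we conclude
\begin{equation}\label{tight}
f\in\{1,q\},\qquad e=0,\qquad\sum_{w\in\cB}\tilde w=0.
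\end{equation}
If $f=1$, then $U=C(x,z)$ is closed, and (i) holds by Theorem
\ref{closedconvex}. Assume $f=q$. For $w\in\cB$ and a block $w'\notin\cB$
we have $\Delta_{ww'}\leq0$. Summing (\ref{gram}) over $w\in\cB$ and using
(\ref{tight}), we find $\Delta_{ww'}=0$.

Suppose $t\in\Gamma_3(x)$ has $n\geq1$ neighbors in $\cB$, and put
$m=|U\cap C(x,t)|$. Since $e=0$, the other blocks of $\cB$ are at distance
$3$ from $t$. So for $w\in\cB$,
$$\langle\tilde w,\hat t\rangle
=(q^2-1)q^{-4}\bigl(q^2A_{wt}+1-|C(x,w)\cap C(x,t)|\bigr).$$
Summing over $\cB$ gives $m=n+q$. Next, for $w\in\cB\cap\Gamma(t)$ we have
$\sum_{w'\in C(t,x)}\Delta_{ww'}=r^2-[3]=q$, and only blocks in $\cB$
contribute. Let $n_u$ denote the number of blocks in $\cB\cap\Gamma(t)$
through the point $u$. Then $\sum n_u=nr$ and $\sum n_u^2=n(n+q)$, and at
most $m$ of the $n_u$ are nonzero. The Cauchy--Schwarz inequality gives
$nr^2\leq(n+q)^2$, that is, $(n-1)(n-q^2)\geq0$. Since $m\leq qr$, either
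$n=1$, or $n=q^2$ and $U\subseteq C(x,t)$.

Let $T$ denote the set of $t$ with $n=q^2$. Counting the common neighbors
in $\Gamma_3(x)$ of pairs in $\cB$, we get
$$|T|\,q^2(q^2-1)=rq^3(q^3-1)-qr\cdot q^2(q^2-1),$$
so $|T|=q^3$. For $t\in T$ we have $C(x,t)=U\cup\{c_t\}$ for some point
$c_t$. If $t,t'\in T$ are at distance $2$, then
$|C(x,t)\cap C(x,t')|\equiv1\pmod q$ by Lemma \ref{triple}(ii), so
$c_t=c_{t'}$. Any $t,t'\in T$ have neighbors in $\cB$ with distinct point
sets, and these two blocks have a common neighbor in $T$. So $c=c_t$ does
not depend on $t$.

Each $t\in T$ is adjacent to $r$ blocks through $c$. Such a block is not in
$\cB$, so its point set is some $F_j\cup\{c\}$. By Lemma \ref{extend} it is
adjacent to at most $q^2$ vertices of $T$. Hence there are at least $qr$
such blocks. There are at most $q$ for each $j$, so there are exactly $q$.
They are therefore all the blocks on any two points of $F_j\cup\{c\}$. Thus
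$C(x,t)=U\cup\{c\}$ is closed, and (ii) holds by Theorem
\ref{closedconvex}.
\end{proof}

\begin{corollary}\label{samec}
With reference to Theorem \ref{hexthm}, the number $f$, and the point $c$
when $f=q$, are the same for all lines of $y$. They are determined by $x$
and any two distinct points of $y$.
\end{corollary}

\begin{proof}
They are determined by a single fibre, so they agree for intersecting
lines. By Lemma \ref{design}, two points of $z$ determine $\cB$, and hence
$U$ and $\hull(x,U)$.
\end{proof}

\section{Each Vertex Lies on a Central Edge}

\begin{theorem}\label{everyvertex}
With reference to Definition \ref{setup}, suppose $D\geq73$. Then $q$ is a
prime power, and each vertex lies on a central edge.
\end{theorem}

\begin{proof}
Observe $r^5\leq q^8$, so $r^{33}<k$. By Lemmas \ref{count} and \ref{pg3},
$q$ is a prime power. Let $x$ be as in Lemma \ref{count}. By Lemma
\ref{extend}, any four points $u_1,u_2,u_3,u_4$ are points of some
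$y\in\Gamma_4(x)$. We have $|\Gamma_4(x)|\leq k^4/([2][3][4])$ and
$[4]^3/([2][3])\leq r^6$. So all but at most $r^{39}k^3$ ordered quadruples
consist of points of a generic vertex. Hence we can fix $u_1\neq u_2$ so
that this holds for all but at most $r^{40}k$ pairs $(u_3,u_4)$.

By Corollary \ref{samec}, all the generic vertices involved give the same
$f$, and the same $c$ if $f=q$. If $f=1$, let $c$ denote any point. By
Theorem \ref{hexthm}, the number of exceptional pairs for $xc$ is at most
$r^{40}k\leq q^{D+64}\leq q^{2D-9}$. So $xc$ is central by Theorem
\ref{criterion}.

Let $S$ denote the set of vertices on no central edge. We have shown
$|S|\leq|X|/2$. The number of edges leaving $S$ is at least
$(k-\theta)|S|(1-|S|/|X|)\geq q^{D-1}|S|/2$. By Lemma \ref{spread} it is at
most $r^5|S|$. So $S$ is empty.
\end{proof}

\section{The Projective Vertices}

We call a vertex $x$ {\em projective} whenever every edge on $x$ is
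central. Suppose this is the case. By Lemma \ref{join}, adjoining a new
point to a convex set through $x$ raises its diameter by one. So two points
lie in a unique quad, and three points lie in a hex. It follows that
$\Gamma(x)$ is a projective space of dimension $D-1$ and order $q$, whose
subspaces are the sets $K(x)$ with $K$ convex and $x\in K$.

\begin{theorem}\label{allproj}
With reference to Definition \ref{setup}, suppose every vertex is
projective. Then $\Gamma\cong\DD_D(q)$, and the maxes are the sets of
generators through a singular point.
\end{theorem}

\begin{proof}
Consider the geometry whose points are the maxes and whose lines are the
convex sets of diameter $D-2$. Each line is in $q+1$ maxes. By Corollary
\ref{modular}, distinct maxes are collinear if and only if they meet.

Let $N$ denote a max, and pick $x\notin N$. The gate $g$ of $x$ in $N$ is
adjacent to $x$, and a convex set through $x$ meets $N$ if and only if it
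contains $g$. So if a line is disjoint from $N$, exactly one max on it
meets $N$; otherwise they all do. Also, some max through $x$ misses $N$.
Hence no point is collinear with all points, and the set $x^\sharp$ of
maxes through $x$ is a maximal singular subspace.

We have $|X|=|N|(1+q^{D-1})$, so there are $[D](q^{D-1}+1)$ maxes. By
Theorem \ref{polar} the geometry is a hyperbolic quadric of rank $D$. The
subspace $x^\sharp\cap y^\sharp$ has codimension $\partial(x,y)$ in
$x^\sharp$. So $x\mapsto x^\sharp$ embeds $\Gamma$ in the connected graph
$\DD_D(q)$, which has the same valency.
\end{proof}

\begin{lemma}\label{unique}
With reference to Definition \ref{setup}, suppose $D\geq73$ and $x$ is not
projective. Then $x$ lies on a unique central edge $x\sigma(x)$. If a quad
through $x$ contains a central edge, then it contains $\sigma(x)$.
\end{lemma}

\begin{proof}
By Theorem \ref{everyvertex} there is a central edge $xc$. Suppose $K$ is
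an edge or quad through $x$ which contains a central edge and misses $c$.
Let $u,u'$ denote points which are in no quad with $x$. By Lemma
\ref{join}, $H=\hull(x,u,u')$ is a hex containing $c$. If $K$ is an edge,
then $K\subseteq H$ for the same reason. If $K$ is a quad, then
$H\subseteq\hull(K,z)$ for a block $z$ on $u,u'$, and this set has diameter
at most $4$. By Corollary \ref{modular}, $H$ contains a point $v\in K(x)$.

In either case $H$ contains one of at most $r$ quads $\hull(x,c,v)$, and
each of these is in fewer than $k$ hexes. So there are at most
$rk[3]^2\leq q^{D+8}$ pairs $u,u'$ as above. By Theorem \ref{criterion}
every edge on $x$ is central, a contradiction.
\end{proof}

\begin{theorem}\label{noproj}
With reference to Definition \ref{setup}, suppose $D\geq73$ and no vertex
is projective. Then $q$ is odd and $\Gamma\cong\Hem_D(q)$.
\end{theorem}

\begin{proof}
By Lemma \ref{unique}, $\sigma$ is an involution. For
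$u\in\Gamma(x)\setminus\{\sigma(x)\}$ the quad $\hull(x,\sigma(x),u)$
contains $\sigma(u)$, so $\sigma$ is an automorphism. Thus $\Gamma$ is the
extended bipartite double of the quotient $\Sigma=\Gamma/\sigma$.

Two vertices of $\Sigma$ at distance $i$ have representatives $x,y$ with
$\partial(x,y)=i$ and $\partial(x,\sigma(y))=i+1$. The neighbors of the
second at distance $i-1$ from the first correspond to $C(y,x)$. Those at
distance $i+1$ correspond to $\Gamma(\sigma(y))\cap\Gamma_{i+2}(x)$. So
$\Sigma$ is distance-regular with $c_i=[i]$, $b_i=q([D-1]-[i])$, and
$a_1=q-1$. The above quads map to cliques of size $q+1$ which cover the
edges of $\Sigma$. Hence $\Sigma$ has no induced $K_{1,1,2}$. By Theorem
\ref{near}, $\Gamma$ is $\DD_D(q)$, or $\Hem_D(q)$ with $q$ odd. In
$\DD_D(q)$ every vertex is projective.
\end{proof}

\begin{lemma}\label{core}
With reference to Definition \ref{setup}, suppose $D\geq73$ and some but
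not all vertices are projective. Then the projective vertices form a max
$M$, and $M\cong\DD_{D-1}(q)$.
\end{lemma}

\begin{proof}
By Lemma \ref{unique}, a nonprojective vertex has at most one projective
neighbor. Let $x$ be projective, and let $Q$ denote a quad through $x$ such
that $Q(x)$ contains a nonprojective vertex. Then
\begin{equation}\label{opp}
\mbox{no vertex $z\in Q\cap\Gamma_2(x)$ is projective.}
\end{equation}
For such $z$ we have $\sigma(z)\in Q(x)$ by Lemma \ref{unique}. The vertex
$\sigma(z)$ is joined to $x$ and $z$ by central edges, so it is projective.
By (\ref{opp}) it is the only projective vertex in $Q(x)$. Hence the
projective vertices in $\Gamma(x)$ form a hyperplane or the whole space.

Choose $x$ so that they form a hyperplane $M(x)$, where $M$ is a max. Pick
$u\in M(x)$. For $z\in\Gamma(u)\setminus M$ the quad $\hull(x,z)$ is not in
$M$, so $z$ is not projective by (\ref{opp}). Hence the projective
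neighbors of $u$ form $M(u)$. By connectivity, all vertices of $M$ are
projective and their neighbors outside $M$ are not. By Corollary
\ref{modular} this accounts for every vertex. Now apply Theorem
\ref{allproj} to $M$, which has type $(D-1,q)$.
\end{proof}

\section{The Extensions of a Dual Polar Graph}

\begin{theorem}\label{extension}
Under the assumptions of Lemma \ref{core}, $\Gamma\cong\Gamma(\cL)$ for a
label system $\cL$ with $n=D-1$.
\end{theorem}

\begin{proof}
Identify $M$ with $\DD_n(q)$. For a nonzero singular vector $v$, let $M_v$
denote the set of generators containing $v$. For $x\in M$, the maxes of
$\Gamma$ through $x$ form a projective space $\Pi_x$, and $M$ is one of its
points. The map $N\mapsto N\cap M$ identifies the quotient $\Pi_x/M$ with
the projective space of $x$. So there is a collineation from $\Pi_x$ to the
projective space of $x\oplus\F_q$ which sends $M$ to $\F_q(0,1)$, and each
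other max containing $M_v$ to a point $\F_q(v,t)$. Fix one such {\em chart}
for each $x$.

For adjacent $x,x'\in M$, the charts differ over $x\cap x'$ by a map
$$(v,t)\mapsto(v,\lambda_{xx'}t+\ell(v)),\qquad
\lambda_{xx'}\in\F_q\setminus\{0\},\quad\ell\in(x\cap x')^*.$$
The four generators in a $4$-cycle have a nonzero common intersection, so
the product of the $\lambda$'s around the cycle is $1$. Fix $x_0\in M$. Any
two vertices of $C(x,x_0)$ have a common neighbor nearer to $x_0$, namely
the gate of $x_0$ in their quad. By induction, the product of the
$\lambda$'s along a geodesic from $x_0$ to $x$ depends only on $x$. We
rescale the charts so that each $\lambda_{xx'}$ is $1$.

For each singular point $\F_qv$, choose a max $N_v\neq M$ containing $M_v$.
Suppose $w\notin M$, and let $x$ denote its neighbor in $M$. For nonzero
$v\in x$ there is a unique max $N$ containing $M_v$ and $w$. Let the chart
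at $x$ send $N$, $N_v$ to $\F_q(v,t)$, $\F_q(v,t')$. Put $\ell_w(v)=t-t'$
and $\ell_w(0)=0$. Since $M_v$ is connected, $t-t'$ depends only on $v$ and
$N$.

As $w$ runs through $\Gamma(x)\setminus M$, the set of maxes in $\Pi_x$
containing $w$ runs through the hyperplanes which miss $M$. Hence the
$\ell_w$ form a coset $\cL(x)$ of $x^*$. Labels on adjacent generators have
a linear difference. This extends to any two generators $x,x'$, since each
generator on a geodesic between them contains $x\cap x'$. So $\cL$ is a
label system.

Suppose $w,w'\notin M$ are adjacent. Their gates $x,x'$ are adjacent, and
each max through $x,x',w$ contains $w'$. So $\ell_w=\ell_{w'}$ on
$x\cap x'$. Conversely, for $x'\in M(x)$ the vertex $w$ has $q$ neighbors
outside $M$ with gate $x'$, and only $q$ labels on $x'$ agree with $\ell_w$
on $x\cap x'$. So $w\mapsto(x,\ell_w)$ gives the isomorphism.
\end{proof}

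\begin{theorem}\label{labels}
With reference to Definition \ref{labeldef}, suppose $n\geq6$. Then
$\Gamma(\cL)\cong\DD_{n+1}(q)$, or $q$ is even and
$\Gamma(\cL)\cong\TD_{n+1}(q)$.
\end{theorem}

\begin{proof}
For orthogonal singular vectors $v,v'$ put
$$\beta(v,v')=\ell(v+v')-\ell(v)-\ell(v'),$$
where $\ell$ is any label on any generator containing $v,v'$. This is well
defined, and $\beta$ determines $\cL$. Fix labels $\ell_0$, $\ell_1$ on
$W_0$, $W_1$. For singular $v$ put
$g(v)=\ell_0(v_0)+\ell_1(v_1)+\beta(v_0,v_1)$. Subtracting $g$ from every
label does not change the graph, so we may assume $g=0$.

Suppose $B(v,v')=0$. Then $v_0,v_0',v_1,v_1'$ span a totally singular space
$S$. On a generator containing $S$, some label agrees with $\ell_0$ on
$S\cap W_0$ and with $\ell_1$ on $S\cap W_1$. It agrees with $g$ on $S$, so
$\beta(v,v')=0$.

Now suppose $B(v,v')=\delta\neq0$. The matrix of pairings of $(v_0,v_0')$
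with $(v_1,v_1')$ is
$P=\bigl(\begin{smallmatrix}0&\delta\\-\delta&0\end{smallmatrix}\bigr)$.
Suppose $a\in W_0$ and $a\cdot v_1=a\cdot v_1'=0$. Then
$\beta(v,a)=\beta(v+v',a)=0$, so $\beta(v+a,v')=\beta(v,v')$. The same
holds with $v,v'$ interchanged, or with $W_0,W_1$ interchanged. So $\beta$
is unchanged when either of the pairs $(v_0,v_0')$, $(v_1,v_1')$ is
replaced by another which gives the matrix $P$. Two independent pairs in
$W_1$ whose spans meet trivially give the matrix $P$ with a common pair in
$W_0$. Since $n\geq6$, any two independent pairs in $W_1$ are in this
position relative to a third. Hence $\beta(v,v')$ depends only on $\delta$.

Write $\beta(v,v')=h(B(v,v'))$. By homogeneity,
$h(\lambda^2\delta)=\lambda h(\delta)$ for all $\lambda,\delta\in\F_q$. If
$q$ is odd, then $\lambda=-1$ gives $h=0$. If $q$ is even, then
$h(\delta)=h(1)\sqrt\delta$. If $h=0$ we have Example \ref{trivial}.
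Otherwise we divide each label by $h(1)$ and obtain Example \ref{twisted}.
\end{proof}

\section{The Classification}

\begin{theorem}\label{main1}
Let $q\geq2$ and $D\geq73$ denote integers. A graph of type $(D,q)$ exists
if and only if $q$ is a prime power. In this case there are exactly two up
to isomorphism. They are $\DD_D(q)$ and $\Hem_D(q)$ if $q$ is odd, and
$\DD_D(q)$ and $\TD_D(q)$ if $q$ is even.
\end{theorem}

\begin{proof}
By Section 3 the listed graphs have type $(D,q)$ and are not isomorphic.
Let $\Gamma$ have type $(D,q)$. Then $q$ is a prime power by Theorem
\ref{everyvertex}. If every vertex is projective, apply Theorem
\ref{allproj}. If none is, apply Theorem \ref{noproj}. Otherwise apply
Theorems \ref{extension} and \ref{labels}.
\end{proof}

\begin{theorem}\label{main2}
A bipartite distance-regular graph with diameter $D\geq73$ is Q-polynomial
if and only if it is one of (i)--(vi) below.
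\begin{enumerate}
\item The $2D$-gon.
\item The $D$-cube.
\item The folded $2D$-cube.
\item $\DD_D(q)$, where $q$ is a prime power.
\item $\Hem_D(q)$, where $q$ is an odd prime power.
\item $\TD_D(q)$, where $q$ is a power of $2$.
\end{enumerate}
\end{theorem}

\begin{proof}
Combine Theorems \ref{caughman} and \ref{main1}.
\end{proof}

\begin{corollary}
Let $Y$ denote an imprimitive P- and Q-polynomial scheme with $D\geq73$
classes. Then $Y$ is the scheme of a polygon, the halved $2D$-cube, the
Johnson graph $J(2D,D)$, or a graph in Theorem \ref{main2}.
\end{corollary}

\begin{proof}
If $Y$ is not a polygon, then it is bipartite or antipodal
\cite[Theorem 4.2.1]{BCN}. An antipodal Q-polynomial graph with valency at
least $3$ is dual bipartite \cite[Section 5]{DKT}. For $D\geq6$, such a
graph is the $D$-cube, the halved $2D$-cube or $J(2D,D)$ by \cite{DT}.
\end{proof}

\begin{remark}
The bound $73$ comes from the estimates in Lemma \ref{count} and Theorem
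\ref{everyvertex}, which we have not tried to optimize. Some bound is
needed, since the incidence graph of any symmetric design with the
parameters of $PG(3,q)$ has type $(3,q)$. We do not know whether Theorem
\ref{main1} holds for all $D\geq4$.
\end{remark}

\end{document}
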